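\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\To}{\longrightarrow}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}

\begin{document}

\title[Lipschitz absorption of $c_0$]{Every Banach space containing $c_0$ absorbs $c_0$ by a Lipschitz isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Banach space $X$ which contains $c_0$ is Lipschitz isomorphic to $X\oplus c_0$. Hence $\ell_\infty$ is not determined by its Lipschitz structure, and every infinite dimensional space $C(K)$, even one on which all injective operators are onto, is Lipschitz isomorphic to its hyperplanes.
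\end{abstract}

\maketitle

\section{Introduction}

The hyperplane problem, which goes back to Banach \cite{banach}, asks whether an infinite dimensional Banach space must be isomorphic to its closed hyperplanes. Gowers \cite{gowers} found the first counterexample, the hereditarily indecomposable spaces of Gowers and Maurey \cite{gowersmaurey} are isomorphic to no proper subspace, and Koszmider \cite{few} showed that the same can happen for a space $C(K)$. Avil\'es and Koszmider \cite{ak} went further and built an infinite dimensional $C(K)$ on which every injective operator is onto. One may ask whether such rigidity is visible in the metric of the space, or belongs to its linear structure alone. For the separable reflexive examples it is visible (Proposition \ref{limits}). We show that for spaces $C(K)$ it never is, and that the mere presence of $c_0$ is responsible for this.

\begin{theorem}\label{main}
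There is an absolute constant $C$ such that for every Banach space $X$ containing an isomorphic copy of $c_0$ there is a bijection
$$F:X\To X\oplus c_0$$
for which both $F$ and $F^{-1}$ are $C$-Lipschitz. Moreover, such an $X$ is Lipschitz isomorphic to all its closed subspaces of finite codimension.
\end{theorem}

If $X$ is separable, then it is linearly isomorphic to $X\oplus c_0$ by Sobczyk's theorem \cite{sobczyk}. Theorem \ref{main} says that this consequence of Sobczyk's theorem survives in all Banach spaces once Lipschitz maps are allowed. It is of interest when no copy of $c_0$ is complemented, as happens in the spaces $C(K)$ mentioned above and in all dual spaces. For the most classical of the latter we prove more.

\begin{theorem}\label{linfty}
The spaces $\ell_\infty$, $\ell_\infty\oplus c_0$, $c_0(\ell_\infty)$ and $\ell_\infty(c_0)$ are Lipschitz isomorphic to each other. In particular, there are Banach spaces which are Lipschitz isomorphic but not linearly isomorphic to $\ell_\infty$, and $c_0$ is a Lipschitz quotient of $\ell_\infty$.
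\end{theorem}

As far as we know, it was an open question whether $\ell_\infty$ is determined by its Lipschitz structure; see \cite{bl, glz, kalton} for this circle of problems. The space $c_0$ is so determined, by a theorem of Godefroy, Kalton and Lancien \cite{gkl}. The first pair of Lipschitz isomorphic, nonisomorphic Banach spaces was found by Aharoni and Lindenstrauss \cite{al}, other nonseparable pairs appear in \cite{dgz, gk}, and a separable pair has recently been presented in \cite{openai}. These nonseparable examples share one mechanism: if a linear quotient map $X\to X/Y$ has a Lipschitz right inverse, then $X$ is Lipschitz isomorphic to $Y\oplus X/Y$. The closest work to ours is that of Kalton \cite{kalton}, who showed that this mechanism applies to a space Lipschitz isomorphic to $\ell_\infty\oplus c_0$, but fails for $\ell_\infty\to\ell_\infty/c_0$, which has no uniformly continuous right inverse on the unit ball.

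Our approach does not look for a right inverse. We construct an explicit Lipschitz isomorphism of $\ell_\infty$ onto $\ell_\infty\oplus c_0$ whose first component changes each sequence only by a null sequence. Such a map can be transplanted to any space containing $c_0$. The main tool is a discrete form of Pitman's transformation \cite{pitman}, the reflection of a path in its running maximum. Discrete variants of it are familiar in probability and in the theory of integrable systems (see for instance \cite{boxball}). As in Lindenstrauss' retraction of $\ell_\infty$ onto $c_0$ \cite{lindenstrauss}, an upper limit serves as the level from which the terms of a sequence are measured.

Some hypothesis on $X$ is needed in both parts of Theorem \ref{main}, and for dual spaces ours is the right one.

\begin{proposition}\label{limits}
Let $X$ be a Banach space.
\begin{enumerate}
\item If $X$ is a dual space and is Lipschitz isomorphic to $X\oplus c_0$, then $X$ contains a copy of $c_0$.
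\item If $X$ is separable, reflexive and isomorphic to no proper subspace, like the space of \cite{gowersmaurey}, then $X$ is Lipschitz isomorphic to no proper closed subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
By a theorem of Heinrich and Mankiewicz \cite{hm} (see also \cite[Chapter 7]{bl}), a separable Banach space which has a bi-Lipschitz embedding into a dual space $Y$ is isomorphic to a subspace of $Y$. For (1) apply this to $c_0$ and $Y=X$. For (2) apply it to $X$ and a proper closed subspace $Y$, which is reflexive and hence a dual space.
\end{proof}

Section 2 reduces Theorem \ref{main} to a statement about $\ell_\infty$, which is proved in Sections 3 and 4. In Section 5 we prove Theorem \ref{linfty} and draw some consequences.

\section{Splittings and spaces containing $c_0$}

All Banach spaces are considered over the reals. We write $\N=\{1,2,\dots\}$ and $\R_+=[0,\infty)$. Subsets of normed spaces carry the induced metric, and finite products and direct sums carry the maximum metric. A Lipschitz isomorphism between metric spaces is a Lipschitz bijection with a Lipschitz inverse, and $M\approx N$ means that there is one from $M$ onto $N$.

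\begin{definition}
Let $Z$ be a Banach space. A $Z$-splitting is a Lipschitz isomorphism
$$\Phi=(\Phi_1,\Phi_2):\ell_\infty\To\ell_\infty\oplus Z$$
such that $\Phi_1(u)-u\in c_0$ for every $u\in\ell_\infty$.
\end{definition}

The shift is a linear isomorphism of $\ell_\infty$ onto $\ell_\infty\oplus\R$, but it is not a splitting. In fact linear maps are excluded by an index argument, of the same kind as the one which gives the rigidity of the spaces in \cite{ak, few}. We record this for contrast only.

\begin{proposition}
If $Z\neq\{0\}$, then no $Z$-splitting is linear.
\end{proposition}

\begin{proof}
If $\Phi$ is linear, then $\Phi_1-Id$ is an operator from $\ell_\infty$ into $c_0$. Such operators are weakly compact, and weakly compact operators on $\ell_\infty$ are strictly singular, by results of Grothendieck \cite{grothendieck}. Thus $\Phi_1$ is a Fredholm operator of index zero on $\ell_\infty$ \cite[Proposition 2.c.10]{lt}. Being onto, it is injective. However, its kernel is $\Phi^{-1}(\{0\}\times Z)$.
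\end{proof}

The point of the definition is that a splitting acts on every space which contains $c_0$.

\begin{proposition}\label{transfer}
Suppose that $\Phi$ is a $Z$-splitting and that $\Phi$ and $\Phi^{-1}$ are $L$-Lipschitz. If a Banach space $X$ contains a copy of $c_0$, then there is a bijection $F:X\To X\oplus Z$ such that $F$ and $F^{-1}$ are $(2L+3)$-Lipschitz.
\end{proposition}

\begin{proof}
By James' distortion theorem \cite{james} there is an operator $j:c_0\To X$ with $\|u\|\leq\|ju\|\leq 2\|u\|$ for all $u\in c_0$. Extending the coordinate functionals from $j(c_0)$ to $X$ by the Hahn--Banach theorem, we obtain an operator $Q:X\To\ell_\infty$ such that $\|Q\|\leq1$ and $Qju=u$ for $u\in c_0$. For $u,v\in\ell_\infty$ and $z\in Z$ put
$$g(u)=\Phi_1(u)-u,\qquad h(v,z)=\Phi^{-1}(v,z)-v.$$
Both maps are $(L+1)$-Lipschitz, and
\begin{equation}\label{gh}
g(u)+h(v,z)=0\quad\text{whenever } \Phi(u)=(v,z).
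\end{equation}
The values of $g$ lie in $c_0$, and by (\ref{gh}) so do the values of $h$. We can therefore define $F:X\To X\oplus Z$ and $G:X\oplus Z\To X$ by
$$F(x)=\big(x+jg(Qx),\ \Phi_2(Qx)\big),\qquad G(y,z)=y+jh(Qy,z).$$
These maps are $(2L+3)$-Lipschitz. It remains to see that they are inverse to each other.

Suppose that $F(x)=(y,z)$. Then $Qy=Qx+g(Qx)=\Phi_1(Qx)$, so $\Phi(Qx)=(Qy,z)$. By (\ref{gh}),
$$G(y,z)=x+jg(Qx)+jh(Qy,z)=x.$$
Suppose now that $G(y,z)=x$. Then $Qx=Qy+h(Qy,z)=\Phi^{-1}(Qy,z)$, so again $\Phi(Qx)=(Qy,z)$. By (\ref{gh}),
$$F(x)=\big(y+jh(Qy,z)+jg(Qx),\ z\big)=(y,z).\qedhere$$
\end{proof}

Thus our task is to construct a $c_0$-splitting.

\section{Reflections instead of shifts}

In this section we extract one real number from a bounded sequence while changing the sequence only by an element of $c_0$. The number will range over a prescribed interval $[-\gamma,\gamma]$, and the change will be of order $\gamma$. This last feature will allow us to perform infinitely many extractions at once.

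For $x\in\ell_\infty$ let $x^{\odd}=(x_1,x_3,\dots)$ and $x^{\even}=(x_2,x_4,\dots)$. We will use the following subsets of $\ell_\infty$:
\begin{align*}
U&=\{x:\ \textstyle\limsup_n x_n=0\}, & U_2&=\{x:\ x^{\odd},x^{\even}\in U\},\\
V&=\{y:\ y\geq0,\ \textstyle\liminf_n y_n=0\}, & V_2&=\{y:\ y^{\odd},y^{\even}\in V\}.
\end{align*}
Note that $U_2\subseteq U$ and $V_2\subseteq V$. The first lemma is the version of Pitman's transformation that we need.

\begin{lemma}\label{reflection}
There is a bijection $R:U\To\R_+\times V$ such that $R$ and $R^{-1}$ are $3$-Lipschitz and, whenever $R(x)=(t,y)$,
\begin{enumerate}
\item $t=\sup_n x_n$,
\item $x+y\in c_0$ and $0\leq x_n+y_n\leq 2t$ for all $n$,
\item $x\in U_2$ if and only if $y\in V_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If real numbers $a,b,\xi,\eta$ satisfy $\xi+\eta=a+b$, then
$$a-\max\{b,\xi\}=\min\{a-b,\ \eta-b\}=\min\{a,\eta\}-b.$$
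Consequently, for such numbers,
\begin{equation}\label{maxmin}
a=\max\{b,\xi\}\quad\Longleftrightarrow\quad b=\min\{a,\eta\}.
\end{equation}

Given $x\in U$, put
\begin{equation}\label{sup}
m_n=\sup_{k>n}x_k\qquad(n\geq0).
\end{equation}
This sequence decreases to $0$. Define $R(x)=(t,y)$, where $t=m_0$ and $y$ is determined by
\begin{equation}\label{sum}
x_n+y_n=m_{n-1}+m_n\qquad(n\geq1).
\end{equation}
Since $m_{n-1}=\max\{m_n,x_n\}$, it follows from (\ref{maxmin}) that $m_n=\min\{m_{n-1},y_n\}$. In particular $y_n\geq m_n\geq0$, and by induction
\begin{equation}\label{inf}
m_n=\min\{t,y_1,\dots,y_n\}\qquad(n\geq0).
\end{equation}
Property (1) is clear, and (2) follows from (\ref{sum}). By (2) we have $\liminf_n y_n=-\limsup_n x_n=0$, so $y\in V$. The same relation between the lower and the upper limit holds along the odd indices and along the even indices, which gives (3).

Conversely, given $(t,y)\in\R_+\times V$, define $m_n$ by (\ref{inf}) and then $x$ by (\ref{sum}). Again $(m_n)$ decreases to $0$, so $x+y\in c_0$ and $x\in U$. Now $m_n=\min\{m_{n-1},y_n\}$, and (\ref{maxmin}) yields $m_{n-1}=\max\{m_n,x_n\}$. Hence
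$$m_n=\max\{x_{n+1},\dots,x_N,m_N\}\qquad\text{for all }N>n.$$
Letting $N\to\infty$, and using $m_N\to0$ and $\sup_{k>n}x_k\geq0$, we obtain (\ref{sup}).

Each of the two constructions therefore recovers the sequence $(m_n)$ used by the other one, and so they are inverse to each other. Finally, $m_n$ is a $1$-Lipschitz function of $x$ by (\ref{sup}) and a $1$-Lipschitz function of $(t,y)$ by (\ref{inf}). By (\ref{sum}), $R$ and $R^{-1}$ are $3$-Lipschitz.
\end{proof}

There are now two ways of reflecting an element of $U_2$. Reflecting the whole sequence identifies $U_2$ with $\R_+\times V_2$. Reflecting its odd and even parts separately identifies $U_2$ with $\R_+^2\times V_2$. Comparing the two, we gain a dimension. Let
$$\Delta=\{(\gamma,d)\in\R^2:\ |d|\leq\gamma\}.$$

\begin{lemma}\label{twoways}
There is a Lipschitz isomorphism $S:\R_+\times V_2\To\Delta\times V_2$ of the form $S(\gamma,y)=(\gamma,d,y')$, where $y'-y\in c_0$ and $\|y'-y\|\leq2\gamma$.
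\end{lemma}

\begin{proof}
Given $(\gamma,y)\in\R_+\times V_2$, let $x=R^{-1}(\gamma,y)$, which belongs to $U_2$. Define $a,b\in\R_+$ and $y'\in V_2$ by
$$R(x^{\odd})=\big(a,(y')^{\odd}\big),\qquad R(x^{\even})=\big(b,(y')^{\even}\big).$$
By Lemma \ref{reflection}, the maps $(\gamma,y)\mapsto x$ and $x\mapsto(a,b,y')$ are Lipschitz isomorphisms of $\R_+\times V_2$ onto $U_2$ and of $U_2$ onto $\R_+^2\times V_2$, respectively. By Lemma \ref{reflection}(1),
$$\gamma=\sup_n x_n=\max\{a,b\}.$$
The map $(a,b)\mapsto(\max\{a,b\},a-b)$ is a Lipschitz isomorphism of $\R_+^2$ onto $\Delta$, its inverse being
$$(\gamma,d)\mapsto\big(\gamma+\min\{d,0\},\ \gamma-\max\{d,0\}\big).$$
Hence $S(\gamma,y)=(\gamma,a-b,y')$ defines a Lipschitz isomorphism onto $\Delta\times V_2$. By Lemma \ref{reflection}(2), both $x+y$ and $x+y'$ are null sequences with terms in $[0,2\gamma]$. Subtracting them, we get the assertions about $y'-y$.
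\end{proof}

To pass from $V_2$ to $\ell_\infty$ we use the following system of coordinates. Put $P=\R^2\times\R_+$.

\begin{lemma}\label{chart}
There is a Lipschitz isomorphism $J:\ell_\infty\To P\times V_2$ with the following property. If $J(x)=(p,y)$ and $J(x')=(p,y')$, then $\|x-x'\|\leq3\|y-y'\|$, and $x-x'\in c_0$ whenever $y-y'\in c_0$.
\end{lemma}

\begin{proof}
For $s=(s_1,s_2)\in\R^2$ write $\overline s=(s_1,s_2,s_1,s_2,\dots)\in\ell_\infty$, and for $x\in\ell_\infty$ let
$$s(x)=\big(\limsup_n x_{2n-1},\ \limsup_n x_{2n}\big).$$
The map $x\mapsto\big(s(x),x-\overline{s(x)}\big)$ is a Lipschitz isomorphism of $\ell_\infty$ onto $\R^2\times U_2$, with inverse $(s,w)\mapsto\overline s+w$. By Lemma \ref{reflection}, the formula
$$J(x)=\big(s(x),\ R(x-\overline{s(x)})\big)$$
then defines a Lipschitz isomorphism onto $\R^2\times\R_+\times V_2=P\times V_2$.

If $p=(s,t)$, then $J^{-1}(p,y)=\overline s+R^{-1}(t,y)$. For fixed $p$ this is a $3$-Lipschitz function of $y$, and it differs from $\overline s-y$ by an element of $c_0$. Both assertions follow.
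\end{proof}

\begin{theorem}\label{interval}
There is a Lipschitz isomorphism $A:\R_+\times\ell_\infty\To\Delta\times\ell_\infty$ of the form $A(\gamma,x)=(\gamma,d,x')$, where
$$x'-x\in c_0\qquad\text{and}\qquad\|x'-x\|\leq6\gamma.$$
\end{theorem}

\begin{proof}
Given $(\gamma,x)$, put successively
$$(p,y)=J(x),\qquad(\gamma,d,y')=S(\gamma,y),\qquad x'=J^{-1}(p,y').$$
This defines $A$ as a composition of three Lipschitz isomorphisms
$$\R_+\times\ell_\infty\To P\times\R_+\times V_2\To P\times\Delta\times V_2\To\Delta\times\ell_\infty.$$
By Lemma \ref{twoways}, $y'-y$ is a null sequence of norm at most $2\gamma$. By Lemma \ref{chart}, $x'-x$ is a null sequence of norm at most $6\gamma$.
\end{proof}

\emph{Remark.} The map $R$ restricts to a Lipschitz isomorphism of $c_0$ onto $\R_+\times c_0^+$, where $c_0^+$ is the positive cone of $c_0$. Hence $c_0\approx c_0^+$.

\section{The construction}

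We will cut a bounded sequence into infinitely many rows and apply Theorem \ref{interval} to all rows but one. The remaining row supplies the parameters $\gamma$, which tend to $0$. The extracted numbers then form a null sequence, subject to bounds which depend on that row. A translation of the row will remove these bounds.

With Theorem \ref{linfty} in mind, we work in slightly greater generality. Throughout this section $I$ is a nonempty countable set. For $d\in\ell_\infty(\N\times I)$ define $d^*\in\ell_\infty$ by
$$d^*_n=\sup\{|d_{k,i}|:\ k\geq n,\ i\in I\}.$$
The sequence $d^*$ is nonnegative and nonincreasing, and $d\mapsto d^*$ is $1$-Lipschitz. Let
$$Z=\{d\in\ell_\infty(\N\times I):\ d^*\in c_0\}=c_0(\ell_\infty(I)).$$
Thus $Z=c_0$ when $I$ is a singleton. For $y\in V_2$ and $k\in\N$ put
$$\gamma_k(y)=\min\{y_1,\dots,y_k\}.$$
Each $\gamma_k$ is a $1$-Lipschitz function from $V_2$ into $\R_+$. Since $\liminf_n y_n=0$, the sequence $(\gamma_k(y))_k$ decreases to $0$. Finally, let
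$$B=\{(y,d)\in V_2\times\ell_\infty(\N\times I):\ |d_{k,i}|\leq\gamma_k(y)\text{ for all }(k,i)\in\N\times I\}.$$

\begin{lemma}\label{translation}
The map $(y,d)\mapsto(y-d^*,d)$ is a Lipschitz isomorphism of $B$ onto $V_2\times Z$.
\end{lemma}

\begin{proof}
Let $y\in V_2$ and $d\in\ell_\infty(\N\times I)$. The pair $(y,d)$ belongs to $B$ if and only if $|d_{k,i}|\leq y_n$ whenever $n\leq k$ and $i\in I$, that is, if and only if $d^*\leq y$.

Suppose that $d^*\leq y$. As $d^*$ is nonincreasing and $\liminf_n y_n=0$, we have $d^*\in c_0$, so $d\in Z$. The sequence $y-d^*$ is nonnegative, and it has the same lower limits as $y$ along the odd and along the even indices. Hence $y-d^*\in V_2$.

Conversely, if $(w,d)\in V_2\times Z$, then $w+d^*\in V_2$ and $d^*\leq w+d^*$, so $(w+d^*,d)\in B$. The maps $(y,d)\mapsto(y-d^*,d)$ and $(w,d)\mapsto(w+d^*,d)$ are inverse to each other, and both are $2$-Lipschitz.
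\end{proof}

\begin{theorem}\label{construction}
There is a Lipschitz isomorphism $\Phi:\ell_\infty\To\ell_\infty\oplus Z$. If $I$ is a singleton, then $\Phi$ can be taken to be a $c_0$-splitting.
\end{theorem}

\begin{proof}
Let $E$ be the $\ell_\infty$-sum of copies of $\ell_\infty$ indexed by $\N\times I$. Partition $\N$ into infinite sets, one labelled by $0$ and the others by the elements of $\N\times I$, and enumerate each of them. This identifies $\ell_\infty$ isometrically with $\ell_\infty\oplus E$. We write $u\in\ell_\infty$ accordingly as $u=(u^0,(u^{k,i}))$, and call the sequences $u^0$ and $u^{k,i}$ the rows of $u$. We define $\Phi(u)=(v,d)$ in four steps.

\medskip
\noindent{\bf Step 1.} Put $(p,y)=J(u^0)$. By Lemma \ref{chart}, the map $u\mapsto(p,y,(u^{k,i}))$ is a Lipschitz isomorphism of $\ell_\infty$ onto $P\times V_2\times E$.

\medskip
\noindent{\bf Step 2.} For $(k,i)\in\N\times I$ define $d_{k,i}\in\R$ and $v^{k,i}\in\ell_\infty$ by
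\begin{equation}\label{rows}
A\big(\gamma_k(y),u^{k,i}\big)=\big(\gamma_k(y),d_{k,i},v^{k,i}\big).
\end{equation}
By Theorem \ref{interval} we have $|d_{k,i}|\leq\gamma_k(y)$ and
\begin{equation}\label{small}
v^{k,i}-u^{k,i}\in c_0,\qquad\|v^{k,i}-u^{k,i}\|\leq6\gamma_k(y)\leq6\|y\|.
\end{equation}
Hence $(y,d)\in B$ and $(v^{k,i})\in E$.

Conversely, let $(y,d)\in B$ and $(v^{k,i})\in E$ be arbitrary. Then $(\gamma_k(y),d_{k,i})\in\Delta$ for every $(k,i)$. Since $A$ is a bijection which preserves the first coordinate, there is exactly one $u^{k,i}$ satisfying (\ref{rows}). These sequences satisfy (\ref{small}), so $(u^{k,i})\in E$. We conclude that
$$\big(y,(u^{k,i})\big)\mapsto\big(y,d,(v^{k,i})\big)$$
is a bijection of $V_2\times E$ onto $B\times E$. The same map $A$ is used in every row, the functions $\gamma_k$ are $1$-Lipschitz, and all the metrics are supremum metrics. So if $A$ and $A^{-1}$ are $L$-Lipschitz, with $L\geq1$, then so are this bijection and its inverse. Carrying $p$ along, we have a Lipschitz isomorphism of $P\times V_2\times E$ onto $P\times B\times E$.

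\medskip
\noindent{\bf Step 3.} Replace $y$ by $w=y-d^*$. By Lemma \ref{translation}, this is a Lipschitz isomorphism of $P\times B\times E$ onto $P\times V_2\times Z\times E$.

\medskip
\noindent{\bf Step 4.} Put $v^0=J^{-1}(p,w)$ and $v=(v^0,(v^{k,i}))$. By Lemma \ref{chart}, the map $(p,w,d,(v^{k,i}))\mapsto(v,d)$ is a Lipschitz isomorphism of $P\times V_2\times Z\times E$ onto $\ell_\infty\oplus Z$.

\medskip
The composition $\Phi$ of these four maps is a Lipschitz isomorphism of $\ell_\infty$ onto $\ell_\infty\oplus Z$. Assume now that $I$ is a singleton. We have to check that $v-u\in c_0$. Since $J(u^0)=(p,y)$, $J(v^0)=(p,w)$ and $y-w=d^*\in c_0$, Lemma \ref{chart} gives $v^0-u^0\in c_0$. By (\ref{small}) the other rows of $v-u$ also belong to $c_0$, and their norms tend to $0$ because $\gamma_k(y)\to0$. Thus, for every $\varepsilon>0$, only finitely many coordinates of $v-u$ exceed $\varepsilon$ in absolute value.
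\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Theorem \ref{construction} and Proposition \ref{transfer}. For the second one, let $Y$ be a closed subspace of $X$ of finite codimension $n$. Then $Y$ contains a finite codimensional subspace of a copy of $c_0$, hence a copy of $c_0$. Since $X$ is isomorphic to $Y\oplus\R^n$ and $c_0$ is isometric to $\R^n\oplus c_0$, the first assertion gives
$$Y\approx Y\oplus c_0\approx Y\oplus\R^n\oplus c_0\approx X\oplus c_0\approx X.\qedhere$$
\end{proof}

\begin{corollary}
Every infinite dimensional space $C(K)$ is Lipschitz isomorphic to its hyperplanes and to a decomposable Banach space. If $X$ is the space of \cite{ak}, on which every injective operator is onto, then there is a bi-Lipschitz map of $X$ into itself which is not onto, and the spaces $X\oplus\R^n$, $n\geq0$, are Lipschitz isomorphic to each other but pairwise not linearly isomorphic.
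\end{corollary}

\begin{proof}
An infinite dimensional $C(K)$ contains $c_0$, so everything except the last claim follows from Theorem \ref{main}. Suppose that $X\oplus\R^n$ is isomorphic to $X\oplus\R^m$, where $n<m$. Any two closed subspaces of the same finite codimension in a Banach space are isomorphic, so $X$ is isomorphic to $X\oplus\R^{m-n}$. This produces an injective operator on $X$ which is not onto, a contradiction.
\end{proof}

The corollary applies in particular to the indecomposable spaces $C(K)$ of \cite{few, plebanek}.

\section{The Lipschitz structure of $\ell_\infty$}

Following \cite{bjlps}, a Banach space $Y$ is a Lipschitz quotient of $X$ if there are a Lipschitz map $q:X\To Y$ and $c>0$ such that the image of every ball $B(x,r)$ contains the ball $B(q(x),cr)$. It was shown in \cite{jlps} that every separable Banach space is a Lipschitz quotient of every \emph{separable} space containing $\ell_1$. Without separability of the domain we obtain the following.

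\begin{proposition}\label{quotient}
The space $c_0$ is a Lipschitz quotient of every Banach space which contains it.
\end{proposition}

\begin{proof}
Let $F=(F_1,F_2):X\To X\oplus c_0$ be as in Theorem \ref{main}. If $x\in X$ and $\|z-F_2(x)\|\leq r/C$, then $x'=F^{-1}(F_1(x),z)$ satisfies $\|x'-x\|\leq r$ and $F_2(x')=z$. So we can take $q=F_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linfty}]
Below, equality signs between spaces denote linear isometries. Theorem \ref{construction}, with $I$ a singleton and with $I=\N$, gives
$$\ell_\infty\approx\ell_\infty\oplus c_0,\qquad\ell_\infty\approx\ell_\infty\oplus c_0(\ell_\infty)=c_0(\ell_\infty).$$
A Lipschitz isomorphism from $X$ onto $Y$, applied in each coordinate, is a Lipschitz isomorphism from $\ell_\infty(X)$ onto $\ell_\infty(Y)$. Therefore
$$\ell_\infty=\ell_\infty(\ell_\infty)\approx\ell_\infty(\ell_\infty\oplus c_0)=\ell_\infty\oplus\ell_\infty(c_0)=\ell_\infty(\R\oplus c_0)=\ell_\infty(c_0).$$
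Each of $\ell_\infty\oplus c_0$, $c_0(\ell_\infty)$ and $\ell_\infty(c_0)$ has $c_0$ as a linear quotient. The space $\ell_\infty$ does not, because all operators from $\ell_\infty$ into $c_0$ are weakly compact \cite{grothendieck}. So none of these three spaces is isomorphic to $\ell_\infty$. The last assertion is a case of Proposition \ref{quotient}.
\end{proof}

The same phenomenon occurs in every dual space which contains $c_0$.

\begin{corollary}
A dual Banach space $X$ is Lipschitz isomorphic to $X\oplus c_0$ if and only if it contains $c_0$. In that case $X$ is Lipschitz isomorphic to a Banach space which is not isomorphic to a complemented subspace of any dual space.
\end{corollary}

\begin{proof}
The equivalence follows from Theorem \ref{main} and Proposition \ref{limits}. A complemented subspace of a dual space is complemented in its own bidual, and $c_0$ is not complemented in $\ell_\infty$. Hence $X\oplus c_0$ is not isomorphic to a complemented subspace of a dual space.
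\end{proof}

Thus neither $H^\infty$ nor any infinite dimensional von Neumann algebra is determined, as a Banach space, by its Lipschitz structure. The single pair $\ell_\infty$, $\ell_\infty\oplus c_0$ shows that Lipschitz isomorphisms preserve neither injectivity, nor the Grothendieck property, nor being a dual space.

Our argument depends on the fact that the coordinates of $c_0$ can be extracted independently of each other. We do not know whether $\ell_\infty$ is Lipschitz isomorphic to $\ell_\infty\oplus C[0,1]$. Nor do we know whether every infinite dimensional Banach space is uniformly homeomorphic to its hyperplanes. By Theorem \ref{main}, a counterexample cannot contain $c_0$.

\end{document}
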